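\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}

\begin{document}

\title{The Cavity Dynamics Alone Forces Ultrametricity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adding one spin to a mean-field spin glass multiplies the weight of each state by $\cosh(\beta\kappa+h)$, where $\kappa$ is a Gaussian field whose covariance is the overlap. Aizenman, Sims and Starr proposed that Parisi's hierarchical ansatz should be explained by stability under this evolution. The results of Arguin, Aizenman, Miller and Panchenko confirm this when stability is assumed under an infinite family of evolutions, and Miller asked whether one evolution suffices for ultrametricity. We prove that it does for the cavity evolution itself. For every $\beta>0$ and $h\neq0$, every quasi-stationary random overlap structure is ultrametric, with no condition on its set of overlaps. The absolute overlaps are ultrametric for $h=0$ as well, and more generally for any spin with finitely many values. Stationarity is not needed either: the evolution makes every initial state asymptotically ultrametric, uniformly in that state and in the dimension. As an application we obtain ultrametricity at all temperatures for non-convex models, such as the bipartite Sherrington--Kirkpatrick model, without perturbing the Hamiltonian.
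\end{abstract}

\maketitle

\section{Introduction}

By a random overlap structure (ROSt) we mean a random pair $(\xi,Q)$, in which $\xi_1\geq\xi_2\geq\cdots\geq0$ are weights with sum one and $Q=(q_{ij})$ is a positive semidefinite matrix with unit diagonal. Given a function $\psi$, the cavity evolution draws a centered Gaussian sequence $(\kappa_i)$ with covariance $Q$, makes the replacement
\begin{equation}\label{eq:evol}
\xi_i\ \longmapsto\ \frac{\xi_ie^{\psi(\kappa_i)}}{\sum_j\xi_je^{\psi(\kappa_j)}},
\end{equation}
and relabels the particles by decreasing weight. The ROSt is \emph{quasi-stationary} for $\psi$ if this preserves its law. A matrix is \emph{ultrametric} if $q_{ij}\geq\min(q_{ik},q_{kj})$ for all $i,j,k$. Particles of weight zero are discarded throughout.

The evolution describes a large system to which one more spin is coupled \cite{ASS03,ASS07}. If the spin takes finitely many values, then $\psi$ belongs to the class $\CS$ of functions
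\[
\psi(x)=\log\sum_{i=1}^kp_ie^{s_ix},\qquad k\geq2,\quad p_i>0,\quad s_1<\cdots<s_k.
\]
The Sherrington--Kirkpatrick (SK) model corresponds to $\psi(x)=\log\cosh(\beta x+h)$ with $\beta>0$.

Aizenman, Sims and Starr \cite{ASS07} asked whether quasi-stationarity accounts for the role of the Ruelle probability cascades in the Parisi solution. When $Q$ is the identity, Ruzmaikina and Aizenman \cite{RA} and Arguin \cite{A07} showed that it characterizes the mixtures of Poisson--Dirichlet laws. The work on general $Q$ assumes \emph{robust} quasi-stationarity, that is, invariance under \eqref{eq:evol} with $\psi$ replaced by its multiples $\lambda\psi$ and $Q$ by each of its entrywise powers. Under this hypothesis the cascades were singled out by Arguin and Aizenman \cite{AA,A08} when $Q$ takes finitely many values, and by Miller \cite{M} when the closure of its set of values has no limit points from below. Arguin \cite{A08} showed that robustness and ergodicity imply the Ghirlanda--Guerra identities \cite{GG}, and Panchenko \cite{P13} proved that these identities always imply ultrametricity. See \cite{AC} for the related notion of stochastic stability.

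Adding a spin provides only one of the evolutions that robustness requires. At the end of \cite[Section 2]{M}, Miller asked whether ultrametricity follows without robustness. For linear $\psi$ it does not, as a product example recalled in Section \ref{sec:rpc} shows. We prove that it does for the functions that come from spins.

\begin{theorem}\label{thm:qs}
Let $(\xi,Q)$ be quasi-stationary for a single $\psi\in\CS$. Then $(|q_{ij}|)$ is almost surely ultrametric. If $\psi(x)=\log\cosh(\beta x+h)$ with $h\neq0$, then $Q$ itself is almost surely non-negative and ultrametric.
\end{theorem}

This is a consequence of a statement about arbitrary initial conditions. Let $G_0$ be a probability measure on the unit sphere of a separable Hilbert space, and let $g_1,g_2,\ldots$ be independent centered Gaussian fields with covariance $\sigma\cdot\sigma'$. After $N$ steps the evolution turns $G_0$ into the random probability measure
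\begin{equation}\label{eq:GN}
G_N(d\sigma)\ \propto\ \exp\Big(\sum_{t=1}^N\psi(g_t(\sigma))\Big)\,G_0(d\sigma).
\end{equation}
Independent samples $\sigma^1,\sigma^2,\ldots$ from $G_N$ are called replicas, and $R_{ll'}=\sigma^l\cdot\sigma^{l'}$ is their overlap array.

\begin{theorem}\label{thm:main}
Fix $\psi\in\CS$ and let $G_0$ depend on $N$ in an arbitrary way. Every subsequential limit in law $R$ of the overlap array as $N\to\infty$ has the following properties.
\begin{enumerate}
\item[(i)] $(|R_{ll'}|)$ is almost surely ultrametric.
\item[(ii)] If $\psi(x)=\log\cosh(\beta x+h)$ with $h\neq0$, then $R_{12}\geq0$ almost surely.
\item[(iii)] There are random probability measures $\mu_1,\mu_2,\ldots$ on $[0,1]$, jointly exchangeable with $R$, such that given $(R_{ll'},\mu_l)_{l,l'\leq n}$ the law of $|R_{1,n+1}|$ is
\[
\frac1n\Big(\mu_1+\sum_{l=2}^n\delta_{|R_{1l}|}\Big).
\]
\end{enumerate}
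In particular, for every $\epsilon>0$,
\[
\lim_{N\to\infty}\ \sup_{G_0}\ \p\big(|R_{23}|<\min(|R_{12}|,|R_{13}|)-\epsilon\big)=0.
\]
\end{theorem}

\noindent Part (iii) is the system of Ghirlanda--Guerra identities, except that each replica carries its own overlap distribution. Neither this feature nor the absolute values in (i) can be removed, as we explain in Section \ref{sec:rpc}. The proof gives no rate of convergence, and it does not treat every nonlinear $\psi$.

Since $G_0$ is arbitrary, Theorem \ref{thm:main} applies to any system that contains many spins attached to the rest by independent Gaussian couplings. Consider $d$ Ising spins divided into finitely many species of positive limiting proportions, and let $s(i)$ be the species of spin $i$. The multi-species SK Gibbs measure is proportional to
\[
\exp\Big(\sum_{i<j}J_{ij}\sigma_i\sigma_j+\sum_ih_{s(i)}\sigma_i\Big),
\]
where the $J_{ij}$ are independent centered Gaussians of variance $A_{s(i)s(j)}/d$. Here $A$ is any symmetric matrix with non-negative entries and no zero row. The overlap seen by species $s$ is
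\[
R^{(s)}(\sigma,\sigma')=\frac{\sum_iA_{s\,s(i)}\sigma_i\sigma'_i}{\sum_iA_{s\,s(i)}}.
\]

\begin{corollary}\label{cor:multi}
For every $A$, all fields and every species $s$, each subsequential limit as $d\to\infty$ of the array $|R^{(s)}|$ is ultrametric. If $h_s\neq0$, each limit of $R^{(s)}$ is non-negative.
\end{corollary}

\noindent In the bipartite model the $R^{(s)}$ are the overlaps of the two layers. Ultrametricity for multi-species models is known after a perturbation of the Hamiltonian \cite{P15}. Without perturbation, Aronow and Lopatto \cite{AL} recently determined the overlap structure of the SK model and of the mixed even $p$-spin models. For those convex models they identify the limit with the cascade of the Parisi measure, which is more than we prove. Corollary \ref{cor:multi} uses neither convexity nor a formula for the free energy.

Panchenko's proof shows that a replica can be duplicated away from itself, and it needs an identity for the indicator function of a ball. Under robustness such identities come from the powers of $Q$, which are not available here. We proceed instead as follows. As in \cite{AA,A08}, we use the past increments of the evolution. In Section \ref{sec:prelim} we condition on their empirical law, so that Gaussian integration by parts gives exact identities without any concentration estimate. Very large increments feel only the asymptotic slopes of $\psi$, and they produce an identity for every even function of the overlaps that is homogeneous of degree one. Such functions detect directions, so the main difficulty is to show that direction determines length. This is done in Section \ref{sec:lines}, using the exponentially small difference between $\psi'$ and its limits together with a counting argument. Indicators of balls then become homogeneous functions, and Section \ref{sec:ultra} concludes by Panchenko's duplication scheme.

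\section{Ruelle Probability Cascades}\label{sec:rpc}

The Ruelle probability cascades \cite{RU} are hierarchies of Poisson processes, and they are quasi-stationary. Their overlap arrays can be described as follows \cite[Chapter 2]{Pbook}. Given a probability measure $\mu$ on $[0,1]$, there is exactly one law of a non-negative, positive semidefinite, exchangeable array that satisfies the identities in Theorem \ref{thm:main}(iii) with every $\mu_l$ equal to $\mu$. It is the law of the overlaps of the cascade with overlap distribution $\mu$. Thus in case (ii) the limit is a mixture of cascades whenever $\mu_1=\mu_2$ almost surely.

Three known constructions show what cannot be improved.

First, let $\xi$ and $\xi'$ be independent Poisson--Dirichlet sequences. Give the particle $(i,j)$ the weight $\xi_i\xi'_j$, and let its overlap with $(i',j')$ be $(\delta_{ii'}+\delta_{jj'})/2$. For linear $\psi$ the two factors evolve separately, so this ROSt is quasi-stationary. The particles $(1,1)$, $(1,2)$, $(2,1)$ have overlaps $1/2$, $1/2$, $0$. Hence the nonlinearity of $\psi$ is essential.

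Second, if $\psi$ is even, each particle of a cascade may be split into two antipodal particles of equal weight. The result is quasi-stationary and has overlaps of both signs.

Third, there is a construction of Arguin, described in \cite[Section 2]{M}. If the smallest overlap of a cascade is zero, then one step of the evolution multiplies its unnormalized weights, in law, by a constant. Two different cascades can have the same constant. The union of independent, mutually orthogonal copies of them is then quasi-stationary, but its particles do not all see the same overlaps. This is why $\mu_l$ has to depend on $l$.

\section{Preliminaries}\label{sec:prelim}

We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. Put
\[
\psi'=s_0+\Delta\varphi,\qquad s_0=\tfrac12(s_1+s_k),\qquad \Delta=\tfrac12(s_k-s_1).
\]
With $c_+=s_k-s_{k-1}$ and $c_-=s_2-s_1$, we have
\begin{equation}\label{eq:phi}
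1\mp\varphi(x)\asymp\min(1,e^{\mp c_\pm x}).
\end{equation}

Fix a subsequence along which the overlap array converges. We may assume that each $G_0$ has finite support. Indeed, for fixed $N$, replacing $G_0$ by the empirical measure of a large sample changes the law of the overlaps arbitrarily little. We place this support in a finite dimensional coordinate subspace of $\ell^2$.

We first enlarge the array by attaching to each replica the directions in which another replica can be predicted from it. Let $\CG_T=\sigma(g_t:T<t\leq N)$, and let $G^T$ be defined as in \eqref{eq:GN} using only the fields with $t>T$. Write $\rho_T=dG_N/dG^T$. By the inequalities of Jensen and H\"older,
\begin{equation}\label{eq:rho}
\E[\rho_T(\sigma)^a\mid\CG_T]\leq C(T,a)\quad\text{for all }a\in\R,
\end{equation}
uniformly in $\sigma$ and $N$. The operators
\[
C_T(\sigma^1)=\E[\sigma^2\otimes\sigma^2\mid\CG_T,\sigma^1]
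\]
have trace one and form a reverse martingale in $T$ for the Hilbert--Schmidt norm. Pass to a further subsequence along which $\E\|C_T\|^2$ converges for every $T$, with limit $c_T\downarrow c_\infty$. Choose $T_N\to\infty$ so slowly that $\E\|C_{T_N}\|^2\to c_\infty$. Then
\begin{equation}\label{eq:mart}
\lim_N\E\|C_T-C_{T_N}\|^2=c_T-c_\infty.
\end{equation}

Let $u_0(\sigma)=\sigma$. Let $u_1(\sigma),u_2(\sigma),\ldots$ be orthonormal eigenvectors of the compression of $C_{T_N}(\sigma)$ to $\sigma^\perp$, listed by decreasing eigenvalue and chosen $\CG_{T_N}$-measurably. Write $u_j^l=u_j(\sigma^l)$, and consider the array of all inner products $u_i^l\cdot u_j^{l'}$ and all values $g_t(u_j^l)$, $t\leq T_N$. It is exchangeable in $l$ and, separately, in $t$. By \eqref{eq:rho} with $T=1$ its entries have bounded moments. We take a further subsequential limit, and from now on work with the limit array.

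We realize the $u_j^l$ as vectors with the limiting inner products, and we keep the notation $\sigma^l=u_0^l$. Let $D_l$ be the closed span of the orthonormal sequence $(u_j^l)_{j\geq0}$, which we identify with $\ell^2$, and let $\Pi_l$ be the projection onto it. Put
\[
m(\sigma)=\Pi_1\sigma,\qquad X(\sigma)=\sigma-m(\sigma),\qquad X_l=X(\sigma^l).
\]
By de Finetti's theorem, the fields $g_1,g_2,\ldots$ are conditionally i.i.d.\ given the inner products and their own empirical law $p$. We write $\E_p$ for integration over a field $g$ with law $p$.

A \emph{frame} is a finite set $J$ of replica indices. Let $\CU_J=\{u_j^l:l\in J,\ j\geq0\}$. The \emph{type} of $J$ consists of the inner products within $\CU_J$ and the marginal of $p$ on $\CU_J$. It generates a $\sigma$-algebra $\CT_J$, and we write $\CT_n$ when $J=[n]=\{1,\ldots,n\}$. A \emph{function over $J$} is a measurable function of the type of $J$ together with one more replica $\sigma^l$. Its value is written $f(\sigma^l)$, and sets over $J$ are defined in the same way. Using regular conditional distributions, define a random measure of total mass $|J|$ by
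\[
M_J(f)=|J|\,\E[f(\sigma^l)\mid\CT_J],\qquad l\notin J,
\]
and write $M_n=M_{[n]}$. We call $f$ \emph{additive} over $J$ if, for every frame $K\supseteq J$, almost surely
\begin{equation}\label{eq:add}
M_K(f)=M_J(f)+\sum_{l\in K\setminus J}f(\sigma^l).
\end{equation}
Constants are additive, and a function that is additive over $J$ is additive over every larger frame. Theorem \ref{thm:main}(iii) asks that functions of $|\sigma\cdot\sigma^1|$ be additive over $\{1\}$.

The purpose of the vectors $u_j^l$ is the following lemma.

\begin{lemma}\label{lem:gen}
Let $E_2,\ldots,E_n$ be sets over $\{1\}$ such that, with positive probability, $\sigma^l\in E_l$ for all $l$. Then for every $\epsilon>0$, with positive probability this holds and in addition $|X_l\cdot X_{l'}|<\epsilon$ for all $2\leq l<l'\leq n$.
\end{lemma}

\begin{proof}
Fix $T$ and return to finite $N$. Let $\p_T$ be the law under which $(\CG_T,\sigma^1)$ is distributed as before, while $\sigma^2,\ldots,\sigma^n$ are conditionally independent with law $\p(\sigma^2\in\cdot\mid\CG_T,\sigma^1)$. By \eqref{eq:rho}, on $\sigma(\CG_T,\sigma^1,\ldots,\sigma^n)$ the densities of $\p$ and $\p_T$ with respect to sampling from $G^T$ are bounded above and below uniformly in $N$. So $\p_T\leq C(T,n)\p$. This bound passes to a subsequential limit for the array of inner products and fields with $t>T$, and that array determines the types.

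Each pair $(\sigma^1,\sigma^l)$ has the same law under $\p_T$ as under $\p$. For $[0,1]$-valued functions $\phi_l$ of these pairs, Jensen's inequality gives
\[
\E_T\prod_l\phi_l=\E\prod_l\E[\phi_l\mid\CG_T,\sigma^1]\geq\Big(\E\prod_l\phi_l\Big)^{n-1}.
\]
The inequality between the two ends passes to the limit for continuous $\phi_l$, and then to indicators by approximation in $L^1$. Thus $\p_T(\sigma^l\in E_l\text{ for all }l)$ has a positive lower bound that does not depend on $T$.

Let $P_j$ project onto the orthogonal complement of $u_0^1,\ldots,u_j^1$. The eigenvalues of $P_jC_{T_N}P_j$ are at most $1/j$ and their sum is at most one. At finite $N$, therefore,
\[
\E_T(P_j\sigma^2\cdot P_j\sigma^3)^2=\E\|P_jC_TP_j\|^2\leq\frac2j+2\E\|C_T-C_{T_N}\|^2.
\]
Let $N\to\infty$ and then $j\to\infty$. By \eqref{eq:mart}, $\E_T(X_2\cdot X_3)^2\leq2(c_T-c_\infty)$. For large $T$ the required event thus has positive probability under $\p_T$, and hence under $\p$.
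\end{proof}

We now use the Gaussian law of the fields. If $V$ is spanned by finitely many elements of $\CU_J$, we identify the restriction $g|_V$ with a vector of $V$ and define
\[
a_v(\sigma)=\E_p\big[\varphi(g(\sigma))\bigm| g|_V=v\big],\qquad v\in V.
\]
Call $f$ \emph{homogeneous} over $J$ if it is a non-negative Borel function of $x=(u\cdot\sigma)_{u\in\CU_J}$ satisfying $f(\lambda x)=|\lambda|f(x)$ for all real $\lambda$.

\begin{proposition}\label{prop:ibp}
Almost surely the following hold for every such $V$.
\begin{enumerate}
\item[(a)] Under $p$, the vector $g|_V$ has a density $e^L$ with respect to the standard Gaussian measure on $V$, and for $w\in V$,
\begin{equation}\label{eq:score}
\partial_wL(v)=\sum_{l\in J}k(\sigma^l)-M_J(k),\qquad k(\sigma)=(w\cdot\sigma)\big(s_0+\Delta a_v(\sigma)\big).
\end{equation}
\item[(b)] $a_v(\sigma)$ is continuous in $v$, and $1\mp a_v(\sigma)\asymp\min(1,e^{\mp c_\pm v\cdot\sigma})$ with constants depending only on $\psi$ and $|J|$.
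\item[(c)] Identity \eqref{eq:add} holds simultaneously for all the functions $(w\cdot\sigma)a_v(\sigma)$ with $v,w\in V$, and for all homogeneous functions over $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $J=[n]$ and $w\in\CU_J$. Let $F$ be a smooth compactly supported function of finitely many values of $g_1$ on $\CU_J$. Let $\Phi$ be a bounded continuous function of finitely many inner products in $\CU_J$ and values of $g_2,g_3,\ldots$ on $\CU_J$. At finite $N$ the maps $u_j$ do not depend on $g_1$, so Gaussian integration by parts gives
\begin{multline*}
\E\big[\Phi\,(g_1(w)F-\partial_wF)\big]\\
=\E\Big[\Phi F\Big(\sum_{l\leq n}(w\cdot\sigma^l)\psi'(g_1(\sigma^l))-n(w\cdot\sigma^{n+1})\psi'(g_1(\sigma^{n+1}))\Big)\Big].
\end{multline*}
This passes to the limit. There it extends to every bounded $\CT_n$-measurable $\Phi$, because $p$ is determined by $g_2,g_3,\ldots$. Averaging over $g_1$, whose conditional law is $p$, we obtain
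\begin{equation}\label{eq:ibp}
\E_p[g(w)F-\partial_wF]=\sum_{l\leq n}k_F(\sigma^l)-M_n(k_F),
\end{equation}
where $k_F(\sigma)=(w\cdot\sigma)\E_p[F\psi'(g(\sigma))]$. By linearity and density, this holds almost surely for all $F$ and all linear combinations $w$. Taking combinations that equal the zero vector shows that $g$ is $p$-almost surely linear on $V$.

The right side of \eqref{eq:ibp} is at most $2n\|\psi'\|_\infty|w|\,\E_p|F|$ in absolute value. Hence $g|_V$ has a density $q$ relative to the Gaussian measure with $|\nabla q|\leq2n\|\psi'\|_\infty q$ in the weak sense. So $L=\log q$ is Lipschitz with this constant, and \eqref{eq:ibp} becomes (a).

Apply the Lipschitz bound to $V+\R\sigma$, in the frame enlarged by $\sigma$. Given $g|_V=v$, we get $g(\sigma)=v\cdot\sigma+b\zeta$, where $0\leq b\leq1$ and $\zeta$ has a density that is continuous in $v$ and lies between the two functions $C^{\pm1}e^{-\zeta^2/2\pm C|\zeta|}$. Now (b) follows from \eqref{eq:phi}.

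The function $L$ is the same whether it is computed in $J$ or in a larger frame $K$. Subtracting the two versions of \eqref{eq:score} gives \eqref{eq:add} for $k$, first for almost every $v$ and then, by continuity, for all $v$. Take $w=v$, replace $v$ by $\pm yv$ in $a_v$, and let $y\to\infty$. This gives \eqref{eq:add} for $s_0\,v\cdot\sigma\pm\Delta|v\cdot\sigma|$. It therefore holds for $s_0\,v\cdot\sigma$, for $|v\cdot\sigma|$ and for $(w\cdot\sigma)a_v(\sigma)$.

A finite even measure on a Euclidean sphere is determined by the integrals of the functions $|v\cdot\sigma|$ \cite[Section 3.5]{SC}. So \eqref{eq:add} holds for every homogeneous function of finitely many coordinates. Consequently, for each $u_*\in\CU_J$, the two sides of \eqref{eq:add} weighted by $|u_*\cdot\sigma|$ induce the same finite measure on the sequence of ratios $(u\cdot\sigma/u_*\cdot\sigma)_{u\in\CU_J}$. Splitting according to the first non-zero coordinate proves (c).
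\end{proof}

Our last tool is a form of Panchenko's duplication property \cite{P13} that needs only one additive function.

\begin{lemma}\label{lem:dup}
Let $n\geq2$, let $f\leq1$ be bounded and additive over $[n]$, and let $\epsilon>0$. Let $\delta\in[0,1)$ be $\CT_n$-measurable. Almost surely on the event $\{M_n(f)\geq n-1+\delta\}$, the following has positive probability given $\CT_n$:
\[
f(\sigma^{n+1})>\delta\qquad\text{and}\qquad|R_{l,n+1}-R_{l1}|\leq\epsilon\ \text{ for }2\leq l\leq n.
\]
\end{lemma}

\begin{proof}
Partition the possible values of $(\sigma\cdot\sigma^l)_{2\leq l\leq n}$ into finitely many cells of side at most $\epsilon$, and let $A$ be the cell of $\sigma^1$. Write $G(\cdot)$ for limiting averages over $\sigma^{n+1},\sigma^{n+2},\ldots$, and put $\alpha=G(1_A)$. The cells of $\sigma^1,\sigma^{n+1},\sigma^{n+2},\ldots$ form an exchangeable sequence. Hence $\alpha>0$, and $\E\alpha^{-1}$ is at most the number of cells.

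Multiply \eqref{eq:add} for $K=[n+j]$ by $\prod_{n<l\leq n+j}1_A(\sigma^l)$ and condition on $\CT_n$. For $\Psi(x)=x^j$ this gives
\[
\E\Big[\Psi(\alpha)\big(M_n(f)-nG(f)\big)+\Psi'(\alpha)\big(G(f1_A)-\alpha G(f)\big)\Bigm|\CT_n\Big]=0.
\]
The identity extends to $\Psi\in C^1[0,1]$. Take $\Psi(x)=1/(x+\eta)$ and let $\eta\downarrow0$. The integrand is dominated by a multiple of $\alpha^{-1}$, so
\[
\E\Big[\alpha^{-1}\big(M_n(f)-(n-1)G(f)-\alpha^{-1}G(f1_A)\big)\Bigm|\CT_n\Big]=0.
\]
Suppose that, given $\CT_n$, almost every replica in $A$ satisfies $f\leq\delta$. Then $G(f)<1$ and $G(f1_A)\leq\delta\alpha$. If $M_n(f)\geq n-1+\delta$, the last integrand is strictly positive, which is impossible.
\end{proof}

\section{Lines}\label{sec:lines}

In this section we prove that the length of the projection $m(\sigma)$ is determined by its direction.

\begin{proposition}\label{prop:key}
Almost surely, if $R_{12}\neq0$ then $|m(\sigma^2)|^2=|R_{12}|$.
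\end{proposition}

For a unit vector $e\in D_1$, the \emph{line} $\ell=\ell_e$ is the set of $\sigma$ for which $m(\sigma)$ is a non-zero multiple of $e$. We write $r(\sigma)=e\cdot\sigma$ and $r_l=r(\sigma^l)$, and we orient $e$ so that $r_1\geq0$. If $\sigma^2\in\ell$, then $R_{12}=r_1r_2$ and $|m(\sigma^2)|=|r_2|$. The assertion is thus that $|r_2|=r_1$ when $r_1>0$.

We call a line \emph{atomic} if $M_1(\ell)>0$ and \emph{diffuse} otherwise. The atomic lines can be enumerated $\CT_1$-measurably. Statements about an atomic line refer to a fixed member of this enumeration, on the event that it exists.

We begin by constructing additive functions that concentrate on one line. Let $V_j$ be the span of $u_0^1,\ldots,u_j^1$ and let $e_j$ be the projection of $e$ onto $V_j$. Let $\E_w$ denote the average over a standard Gaussian vector $w$ in $V_j\cap e^\perp$. For $y>0$ define, with $V=V_j$,
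\[
f^e_{j,y}(\sigma)=|r(\sigma)|1_\ell(\sigma)-(e_j\cdot\sigma)\,\E_w\,a_{ye_j+jw}(\sigma).
\]
These functions are bounded by $2$. By Proposition \ref{prop:ibp}(c) they satisfy \eqref{eq:add} over $\{1\}$, simultaneously for all $e$.

Off $\ell$ they tend to zero as $j\to\infty$. This is clear if $m(\sigma)=0$. Otherwise the variance of $w\cdot\sigma$ has a positive limit, and the claim follows from Proposition \ref{prop:ibp}(b) and the symmetry of $w$. On $\ell$ we have $w\cdot\sigma=0$, and Proposition \ref{prop:ibp}(b) applies directly. With $c=\min(c_+,c_-)$, we conclude that
\begin{equation}\label{eq:line}
\text{every limit point of }f^e_{j,y}+f^{-e}_{j,y}\text{ as }j\to\infty\text{ is }\asymp|r|e^{-cy|r|}1_\ell.
\end{equation}

For an atomic line, these are functions over $\{1\}$. Additivity is preserved by weak-$*$ limits in $L^\infty$ of the law of the type of $\{1,2\}$, as one sees by multiplying \eqref{eq:add} by a bounded $\CT_K$-measurable variable and taking expectations. So for each integer $y\geq1$ there is an additive function
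\begin{equation}\label{eq:fy}
f_y\asymp|r|e^{-cy|r|}1_\ell.
\end{equation}

\begin{lemma}\label{lem:diffuse}
Almost surely, if $\sigma^2$ lies on a diffuse line then $|m(\sigma^2)|^2=|R_{12}|$. If almost surely no diffuse line contains two replicas with $r$ of opposite signs, then the same holds with $R_{12}$ in place of $|R_{12}|$.
\end{lemma}

\begin{proof}
Let $\ell$ be the line of $\sigma^2$, and suppose that it is diffuse. Apply \eqref{eq:add} with $J=\{1\}$ and $K=[2]$ to the function in \eqref{eq:line}. Its $M_1$-integral tends to zero as $j\to\infty$, so Fatou's lemma gives
\[
M_2\big(|r|e^{-cy|r|}1_\ell\big)\leq Ce^{-cy|r_2|}\quad\text{for all }y.
\]
Hence $|r_3|\geq|r_2|$ almost surely when $\sigma^3\in\ell$. By exchangeability, any two replicas on the same diffuse line have the same value of $|r|$.

Suppose that $\sigma^2,\ldots,\sigma^n$ lie on diffuse lines, and let $U$ be the union of these lines. By what we just proved, $1_U$ agrees at all replicas other than $\sigma^1$ with a function that is homogeneous over $\{1\}$ and has $M_1$-integral zero. Therefore $1_U$ is additive over $[n]$, and $M_n(1_U)=n-1$.

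Let $z\in\ell^2$ be such that for every $\eta>0$, with positive probability, $\sigma^2$ lies on a diffuse line and $|m(\sigma^2)-z|<\eta$. Almost every value of $m(\sigma^2)$ on a diffuse line is such a point. By exchangeability, $\sigma^2,\ldots,\sigma^n$ all have this property with positive probability. By Lemma \ref{lem:gen} with $n$ large, we may also require that their average $\bar\sigma$ be within $2\eta$ of $z$.

Lemma \ref{lem:dup} with $\delta=0$ now produces a replica $\sigma'\in U$ with $|\bar\sigma\cdot(\sigma'-\sigma^1)|\leq\eta$. Since $m(\sigma')=\pm m(\sigma^l)$ for some $2\leq l\leq n$,
\[
z\cdot\sigma^1=z\cdot\sigma'+O(\eta)=\pm|z|^2+O(\eta).
\]
Let $\eta\to0$ and recall that $R_{12}=m(\sigma^2)\cdot\sigma^1$. Under the additional hypothesis the sign is $+$.
\end{proof}

\begin{lemma}\label{lem:atomic}
Let $\ell$ be an atomic line. Let $f$ be additive over $\{1\}$, with $0\leq f\leq C|r|1_\ell$. Almost surely on $\{M_1(f)>0\}$, for every $\eta>0$,
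\begin{equation}\label{eq:near}
M_1\big(f>\tfrac12M_1(f),\ |r-r_1|<\eta\big)>0.
\end{equation}
Moreover, almost surely, the essential infimum of $|r|$ on $\ell$ under $M_1$ equals $r_1$.
\end{lemma}

\begin{proof}
Let $f^*$ be the essential supremum of $f$ under $M_1$, and let $\theta=M_1(f)/f^*$. Suppose the first assertion is false. Then for some $\eta,b>0$ there is an event $\Omega\in\CT_1$ of positive probability on which $f^*\geq b$ and \eqref{eq:near} fails.

With positive probability, $\Omega$ occurs and $f(\sigma^l)\geq(1-\theta/2n)f^*$ for $2\leq l\leq n$. In that case $|r_l|\geq b/2C$ for these $l$. By Lemma \ref{lem:gen} with $n$ large, we may also require that
\[
\bar\sigma=\frac1{n-1}\sum_{l=2}^n\frac{\sigma^l}{r_l}=e+\frac1{n-1}\sum_{l=2}^n\frac{X_l}{r_l}
\]
be within $\eta/4$ of $e$. Additivity gives $M_n(f/f^*)\geq n-1+\theta/2$. By Lemma \ref{lem:dup}, with positive probability there is a replica $\sigma'$ such that $f(\sigma')>M_1(f)/2$ and $|\bar\sigma\cdot(\sigma'-\sigma^1)|<\eta/2$. Then $|r(\sigma')-r_1|<\eta$, which contradicts the definition of $\Omega$.

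Apply the first assertion to $f_y$ from \eqref{eq:fy}. It shows that $r_1$ lies in the support of $r$ on $\ell$, and also that $M_1(f_y)\leq Ce^{-cyr_1}$. Letting $y\to\infty$ shows that $|r|\geq r_1$ almost everywhere on $\ell$.
\end{proof}

Lemmas \ref{lem:diffuse} and \ref{lem:atomic} give one half of Proposition \ref{prop:key}. By exchangeability, almost surely,
\begin{equation}\label{eq:half}
|\Pi_l\sigma^{l'}|^2\geq|R_{ll'}|\quad\text{for all }l\neq l'.
\end{equation}
For the other half we will show that two different radii on one line lead to a violation of \eqref{eq:half} when one looks from the larger radius.

Fix an atomic line $\ell$ and a number $a>0$, and work on the event $r_1>0$. For $\sigma\in\ell$ put $Y(\sigma)=X(\sigma)/r(\sigma)$, and write $Y_l=Y(\sigma^l)$. Then $\sigma/r(\sigma)=e+Y(\sigma)$, and replicas on $\ell$ satisfy $|Y|\leq1/r_1$. For $\sigma^l\in\ell$ let
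\[
B_l=\{\sigma\in\ell:Y(\sigma)\cdot Y_l>a\}.
\]
For $A\subseteq\ell$, write $W_J(A)=M_J(|r|1_A)$. The function $|r|1_{B_l}$ is homogeneous over $\{1,l\}$.

\begin{lemma}\label{lem:count}
Almost surely, if $r_1>0$ and $\sigma^2\in\ell$, then $W_{\{1,2\}}(B_2)\leq|r_2|$.
\end{lemma}

\begin{proof}
Otherwise there is $\delta>0$ such that, with positive probability, $r_1\geq\delta$, $\sigma^2\in\ell$ and $W_{\{1,2\}}(B_2)\geq|r_2|+\delta$. By Lemma \ref{lem:gen}, for every $n$ there is a positive probability that $\sigma^2,\ldots,\sigma^n$ all have this property, and that
\[
|X_l\cdot X_{l'}|<\min(1/n,a\delta^2)\quad\text{for }l\neq l'.
\]
Then $\sigma^{l'}\notin B_l$ for $l'\neq l$. By additivity, $W_J(B_l)$ has the same value in every frame $J\subseteq[n]$ containing $1$ and $l$. Likewise $\beta_{ll'}=W_J(B_l\cap B_{l'})$ has the same value in every frame $J\subseteq[n]$ containing $1,l,l'$.

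The Gram matrix of $X_2,\ldots,X_n$ has norm at most $2$, and a replica $\sigma\in B_l$ satisfies $|\sigma\cdot X_l|>a\delta^2$. So each replica belongs to at most $C=2/(a\delta^2)^2$ of the sets $B_l$. Computing in the frame $[n]$ gives $\sum_{l<l'}\beta_{ll'}\leq C^2n$.

Fix $k>2/\delta$. Averaging over subsets shows that, for large $n$, some $I\subseteq\{2,\ldots,n\}$ of size $k$ has $\sum_{l<l'\in I}\beta_{ll'}\leq1$. In the frame $J=\{1\}\cup I$, additivity of $|r|1_\ell$ and Bonferroni's inequality yield
\[
1+\sum_{l\in I}|r_l|\ \geq\ W_J(\ell)\ \geq\ \sum_{l\in I}(|r_l|+\delta)-1.
\]
This contradicts $k\delta>2$.
\end{proof}

\begin{lemma}\label{lem:proj}
Almost surely, if $r_1>0$, $\sigma^2,\sigma^3\in\ell$ and $Y_2\cdot Y_3<a$, then $|\Pi_2\sigma^3|^2\leq(1+a)r_3^2$.
\end{lemma}

\begin{proof}
Fix $z\in\ell^2$, viewed as a vector of $D_2$, and $\eta>0$. Let
\[
A=\{\sigma\in\ell:\ Y(\sigma)\cdot Y_2<a,\ \ |\Pi_2\sigma/r(\sigma)-z|<\eta\}.
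\]
The function $|r|1_A$ is homogeneous over $[2]$. Suppose that $W_{[2]}(A)>0$. We claim that for every $n$, with positive conditional probability, $\sigma^3,\ldots,\sigma^n$ lie in $A$ and satisfy $Y_l\cdot Y_{l'}\leq a$ for $l\neq l'$.

Given such replicas, additivity shows that
\[
W_{[n]}(A)>\sum_{l=3}^n|r_l|.
\]
None of the other replicas $\sigma^2,\ldots,\sigma^n$ lies in $B_l$, so additivity and Lemma \ref{lem:count} give $W_{[n]}(B_l)\leq|r_l|$ for $3\leq l\leq n$. Hence $A\setminus\bigcup_{l=3}^nB_l$ has positive $M_n$-measure, and the claim follows by induction.

The average of $\sigma^l/r_l=e+Y_l$ over $3\leq l\leq n$ has squared norm at most $1+a+1/((n-2)r_1^2)$. Its projection onto $D_2$ is within $\eta$ of $z$. Letting $n\to\infty$ gives $|z|\leq\sqrt{1+a}+\eta$.

Finally, $\sigma^3\in A$ implies $W_{[2]}(A)>0$ almost surely. The lemma follows by letting $(z,\eta)$ run over a countable dense set.
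\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemmas \ref{lem:diffuse} and \ref{lem:atomic}, it remains to exclude the possibility that $\sigma^2$ lies on an atomic line with $|r_2|>r_1>0$. In that case $M_2(f_y)\geq M_1(f_y)$ for all $y$, by additivity. Let $y\to\infty$ and use \eqref{eq:fy} and the last assertion of Lemma \ref{lem:atomic}. We find that $M_2$ charges the set $\ell\cap\{|r|<|r_2|\}$.

So there are constants $0<\delta<s<s'$ such that, with positive probability,
\[
r_1>\delta,\qquad\sigma^2,\sigma^3\in\ell,\qquad|r_3|<s,\qquad|r_2|>s'.
\]
Choose $a>0$ with $(1+a)s<(1-a)s'$. By Lemma \ref{lem:gen} we may also require that $|Y_2\cdot Y_3|<a$. Since $R_{23}=r_2r_3(1+Y_2\cdot Y_3)$, Lemma \ref{lem:proj} gives
\[
|\Pi_2\sigma^3|^2\leq(1+a)r_3^2<(1-a)|r_2r_3|\leq|R_{23}|.
\]
This contradicts \eqref{eq:half}.
\end{proof}

\section{Ultrametricity}\label{sec:ultra}

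We can now recover the identities that robustness would have supplied.

\begin{proposition}\label{prop:ultra}
Every bounded measurable function of $|\sigma\cdot\sigma^1|$ is additive over $\{1\}$, and $(|R_{ll'}|)$ is almost surely ultrametric.
\end{proposition}

\begin{proof}
For $s\geq0$, consider the function
\[
\frac{|m(\sigma)|^2}{|\sigma\cdot\sigma^1|}\,1\big\{(\sigma\cdot\sigma^1)^2>s|m(\sigma)|^2\big\},
\]
taken to be zero when $\sigma\cdot\sigma^1=0$. It is homogeneous over $\{1\}$. By Proposition \ref{prop:key} it equals $1\{|\sigma\cdot\sigma^1|>s\}$ at almost every replica. Since constants are also additive, the first assertion follows.

The remaining argument is that of \cite{P13}. On the event that $|R_{1l}|\leq s$ for $2\leq l\leq n$, the additive function $f=1\{|\sigma\cdot\sigma^1|\leq s\}$ satisfies $M_n(f)\geq n-1$. Apply Lemma \ref{lem:dup} with $\delta=0$ and use compactness. It follows that every matrix in the support of the law of $(R_{ll'})_{l,l'\leq n}$ extends to a matrix in the support for $n+1$ replicas such that
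\[
R_{l,n+1}=R_{l1}\ \text{ for }2\leq l\leq n,\qquad|R_{1,n+1}|\leq\max_{2\leq l\leq n}|R_{1l}|.
\]

Suppose the support for three replicas contains a matrix with $|R_{12}|=a$, $|R_{13}|=b$, $|R_{23}|=b'$ and $a\geq b>b'$. Duplicating each replica repeatedly gives three groups of $k$ unit vectors. The absolute overlaps between the groups are $a,b,b'$, and those within each group are at most $a$. Let $z_i$ be the average of $\sigma\otimes\sigma$ over group $i$. Then $|z_i|^2\leq a^2+1/k$ and $z_1\cdot z_2=a^2$, so $|z_1-z_2|^2\leq2/k$. Therefore
\[
b^2-(b')^2=(z_1-z_2)\cdot z_3\leq\sqrt{2/k},
\]
which is false for large $k$.
\end{proof}

An external field enters the exponentially small corrections to the slopes of $\psi$, and through them it fixes the sign of the overlap.

\begin{proposition}\label{prop:pos}
If $\psi(x)=\log\cosh(\beta x+h)$ with $h\neq0$, then $R_{12}\geq0$ almost surely.
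\end{proposition}

\begin{proof}
By the symmetry $g\mapsto-g$ we may assume that $h>0$. Here $s_0=0$, $\varphi(x)=\tanh(\beta x+h)$ and $c_\pm=2\beta$. By Proposition \ref{prop:key}, a line $\ell$ with $r_1>0$ is almost surely the union of the two halves $\ell^\pm=\ell\cap\{r=\pm r_1\}$. We claim that, almost surely when $\sigma^2\in\ell^\pm$,
\begin{equation}\label{eq:ratio}
\lim_{y\to\infty}\limsup_{j\to\infty}\bigg|\frac{f^{-e}_{j,y}(\sigma^2)}{f^{e}_{j,y}(\sigma^2)}-e^{\pm4h}\bigg|=0.
\end{equation}
We treat $\ell^+$. The other case follows by exchanging $e$ and $-e$.

Let $v=ye_j+jw$. Write the component of $\sigma^2$ orthogonal to $V_j$ as $bu$, with $|u|=1$ and $b\geq0$. Let $\pi_v$ be the conditional density of $\zeta=g(u)$ given $g|_{V_j}=v$. If $b=0$, no averaging over $\zeta$ is needed below. With $L$ the log-density on $V_j+\R\sigma^2$,
\[
\frac{d}{d\zeta}\log\frac{\pi_v(\zeta)}{\pi_{-v}(-\zeta)}=\partial_uL(v+\zeta u)+\partial_uL(-v-\zeta u).
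\]
We evaluate the right side by \eqref{eq:score} with $J=[2]$. We have $u\cdot\sigma^1=0$. A replica $\tau$ with $m(\tau)=0$ has $\tau\cdot\sigma^1=0$, and hence $\tau\cdot\sigma^2=0$ by Proposition \ref{prop:ultra}. So $u\cdot\tau=0$, and such replicas do not contribute. For every other $\tau$, including $\sigma^2$, the quantity $|v\cdot\tau|$ tends to infinity in probability over $w$, as $j\to\infty$ and then $y\to\infty$. By Proposition \ref{prop:ibp}(b),
\[
a_{v+\zeta u}(\tau)+a_{-v-\zeta u}(\tau)\longrightarrow0
\]
in the same sense, locally uniformly in $\zeta$.

The displayed derivative is therefore bounded and tends to zero. The densities $\pi_v$ have uniform Gaussian tails, so
\[
\frac{\int e^{2\beta b\zeta}\pi_{-v}(\zeta)\,d\zeta}{\int e^{-2\beta b\zeta}\pi_v(\zeta)\,d\zeta}\longrightarrow1
\]
in probability, and both integrals are bounded above and below. Now use $1\mp\tanh x=2e^{\mp2x}+O(e^{\mp4x})$, together with the fact that $v\cdot\sigma^2=yr_1|e_j|^2$ does not depend on $w$. This gives
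\[
\frac{\E_w(1+a_{-v}(\sigma^2))}{\E_w(1-a_v(\sigma^2))}\longrightarrow e^{4h},
\]
which proves \eqref{eq:ratio}.

Put $F_{j,y}=e^{2\beta yr_1}(e^{4h}f^e_{j,y}-f^{-e}_{j,y})$. As $j\to\infty$ and then $y\to\infty$, it follows from \eqref{eq:line} and \eqref{eq:ratio} that $F_{j,y}$ tends to zero off $\ell^-$, while its limit points on $\ell^-$ are $\asymp r_1$. It is bounded for each fixed $y$, and its limit points in $j$ are bounded uniformly in $y$.

If $\ell$ is atomic, two weak-$*$ limits give an additive function $F\asymp|r|1_{\ell^-}$. Were $M_1(\ell^-)$ positive, \eqref{eq:near} would give points of $\ell^-$ with $r$ close to $+r_1$. So $M_1(\ell^-)=0$.

If $\ell$ is the diffuse line of $\sigma^2$, then $r_1>0$ by Lemma \ref{lem:diffuse}. When $\sigma^2\in\ell^+$, the identity $M_2(F_{j,y})=M_1(F_{j,y})+F_{j,y}(\sigma^2)$ and Fatou's lemma give $M_2(\ell^-)=0$. Thus no diffuse line has replicas on both halves, and the second part of Lemma \ref{lem:diffuse} applies.
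\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (i) and (ii) are Propositions \ref{prop:ultra} and \ref{prop:pos}. For (iii), let $\mu_l$ be the conditional law of $|R_{ll'}|$, $l'\neq l$, given $\CT_{\{l\}}$. The required identity, conditional on the larger $\sigma$-algebra $\CT_n$, is the first assertion of Proposition \ref{prop:ultra}. The uniform statement follows by compactness, since the sequence of initial measures was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qs}]
Choose unit vectors $v_i$ with Gram matrix $Q$, and put $G_0=\sum_i\xi_i\delta_{v_i}$. The measure $G_N$ is the result of $N$ steps of \eqref{eq:evol}. By quasi-stationarity, the law of its overlap array does not depend on $N$. Apply Theorem \ref{thm:main}, whose conclusions also hold for a random $G_0$ independent of the fields, because they are uniform in $G_0$. It follows that the overlaps of replicas from $G_0$ have the stated properties almost surely. Every particle of positive weight appears among the replicas.
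\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:multi}]
Fix $N$ and single out $N$ spins of species $s$. Let $G_0$ be the Gibbs measure of the remaining spins with these $N$ spins deleted. We map it to the unit sphere by normalizing the vector $(A_{s\,s(i)}^{1/2}\sigma_i)_i$.

The couplings to the chosen spins produce $N$ independent Gaussian fields, independent of $G_0$. Their covariance is $\beta_d^2\,\sigma\cdot\sigma'$, where $\beta_d$ converges to some $\beta>0$. Replace $\beta_d$ by $\beta$ and delete the couplings among the chosen spins. For fixed $N$, this changes the Gibbs measure by $o(1)$ in expected total variation as $d\to\infty$.

Summing over the chosen spins now gives exactly \eqref{eq:GN}, with $\psi(x)=\log\cosh(\beta x+h_s)$. The overlap on the sphere differs from $R^{(s)}$ by $O(N/d)$. Let $d\to\infty$ and then $N\to\infty$, and apply Theorem \ref{thm:main}.
\end{proof}

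\end{document}
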